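\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Total positivity and hitting kernels]
{Total positivity and the characterization of hitting kernels}
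\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass{Primary 35R30; Secondary 15B48, 31A25, 37K15, 60J60}

\keywords{Total positivity, hitting probability, Dirichlet-to-Neumann map,
Calder\'on problem, sum rule.}

\begin{abstract}
We determine which kernels on the circle are hitting kernels (equivalently,
Dirichlet-to-Neumann kernels) of conductivities $\gamma$ in the disk with
$\nabla\log\gamma\in L^2$ and $\gamma=1$ near the boundary. Apart from
elementary linear requirements, the condition is total positivity with a
polynomial margin: every $n\times n$ minor is at least $cn^{-C}$ times the
corresponding minor for Brownian motion. The best exponent $C$ is
$\frac1{8\pi}\int|\nabla\log\gamma|^2$. The kernels of smooth conductivities
are characterized as well.
\end{abstract}

\maketitle

\section{Introduction}

\begin{flushright}
\begin{minipage}{4.2in}
\small\textsl{``It may be,'' said Pooh. ``Sometimes it is, and sometimes it
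isn't. You never can tell with paw-marks.''}
\begin{flushright}
A.~A.~Milne, \emph{Winnie-the-Pooh}, Chapter~III
\end{flushright}
\end{minipage}
\end{flushright}

\bigskip

Fill the unit disk with a material of conductivity $\gamma$, and release a
particle diffusing in it next to a boundary point~$x$. Let $K_\gamma(x,y)$ be
the suitably normalized density of the point $y$ at which the particle hits
the boundary. In electrical terms, $K_\gamma(x,y)$ is the current leaving
at~$x$ in response to a voltage concentrated at~$y$, so $-K_\gamma$ is the
kernel of the Dirichlet-to-Neumann map. For Brownian motion, where
$\gamma\equiv1$, this \emph{hitting kernel} is $K_0(x,y)=1/(\pi|x-y|^2)$.

Now suppose that we are handed a function $K(x,y)$ and nothing else. Can we
tell whether some conductivity produced it?

This is the \emph{characterization problem} in Calder\'on's inverse
conductivity problem. It is known that $\gamma$, if it exists, is unique and
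can be reconstructed \cite{nachman, AP, NRT}. Much less is known about
existence. Planarity imposes a necessary condition: if the points
$a_1,\dots,a_n$ lie on one side of the disk and the arcs $B_1,\dots,B_n$ on
the other, then the matrix with entries $\int_{B_j}K(a_i,y)\,|dy|$ is totally
positive. This was proved by Ingerman and Morrow~\cite{IM}, and explained by
Fomin~\cite{fomin}, who showed that such determinants count families of
trajectories that avoid each other's loop erasures. For finite resistor
networks, inequalities of this kind are also sufficient \cite{CGV, CIM}. In
the continuum they are not.

We show that what is missing is a lower bound on the size of the determinants.
Here is the main result, with the definitions postponed. Consider
conductivities that are equal to~$1$ near the boundary and have finite
\emph{energy}
\[
E(\gamma)=\frac1{8\pi}\int|\nabla\log\gamma|^2 .
\]
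For each of them, $K_\gamma-K_0$ is symmetric, real-analytic, and has mean zero
in each variable. Given any kernel $K$ with these three properties, divide
each of its $n\times n$ determinants by the same determinant for $K_0$, and
let $\theta_n$ be the infimum of these ratios; the points and the arcs are now
allowed to be in any position. Then \emph{$K$ is the hitting kernel of such a
conductivity if and only if $\theta_n$ is positive and decays no faster than
a power of~$n$.} In that case
\begin{equation}
\label{eq:sum-rule}
\lim_{n\to\infty}\frac{\log(1/\theta_n)}{\log n}=E(\gamma).
\end{equation}
To our knowledge, this is the first description of the Dirichlet-to-Neumann
maps of a full regularity class of planar conductivities, with no symmetry
assumed. It is a two-dimensional counterpart of the theorem of Killip and
Simon~\cite{KS}, in which a sum rule singles out the spectral measures of
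square-summable perturbations of the free Jacobi matrix.

Sections~\ref{sec:kernels}--\ref{sec:fourier} are preparatory.
Section~\ref{sec:kernels} defines hitting kernels and their minors,
Section~\ref{sec:earlier} recalls earlier work on the characterization
problem, and Section~\ref{sec:fourier} collects the analytic tools.
The new results occupy Sections~\ref{sec:energy}--\ref{sec:main}. We first
estimate the minors of $K_\gamma$ (Theorem~\ref{th:energy}). We then show that
an average of the minors of any kernel, taken over random matrix eigenvalues,
is a Fredholm determinant of scattering theory (Theorem~\ref{th:average}).
This leads to the characterization (Theorem~\ref{th:main}) and to its version
for smooth conductivities (Corollary~\ref{cor:smooth}).

\section*{Acknowledgments}

The determinants studied here come from \cite{fomin, IM}, and the idea of
characterizing data by a sum rule comes from~\cite{KS}. The proof relies on
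the theorems of Nachman, Regev and Tataru~\cite{NRT} quoted in
Section~\ref{sec:fourier}. The Fredholm determinant in
Section~\ref{sec:averages} is a real form of the Segal--Wilson
$\tau$-function~\cite{SW}. The identities in Lemma~\ref{lem:waves} are
versions of standard ones for $\tau$-functions and the
$\db$-method~\cite{BC}, and Step~3 in the proof of Theorem~\ref{th:main} adapts
the reality condition of Grinevich and Manakov~\cite{GM}.

\section{Conductivities and their hitting kernels}
\label{sec:kernels}

Let $\DD$ be the unit disk and $\TT$ the unit circle. We write
$\partial_\theta$ for the counterclockwise derivative along~$\TT$, and
$\partial_r$ for the outward normal derivative. Integrals over planar sets are
taken with respect to area.

For $0<\rho<1$, let $\cG_\rho$ be the set of conductivities
$\gamma=e^{2\varphi}$ such that $\varphi\in H^1(\CC)$ is real and vanishes for
$|z|>\rho$. Put $\cG=\bigcup_{\rho<1}\cG_\rho$. Such a $\gamma$ need not be
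bounded, but Trudinger's inequality gives $\gamma^{\pm1}\in L^p(\DD)$ for all
$p<\infty$. Hence the completion $H^1_0(\gamma)$ of $C_c^\infty(\DD)$ in the
norm $(\int\gamma|\nabla w|^2)^{1/2}$ is contained in $W_0^{1,p}(\DD)$ for all
$p<2$.

For each harmonic function $u_0$ in $\DD$, there is a unique
$w\in H_0^1(\gamma)$ such that $u=u_0+w$ solves
$\operatorname{div}(\gamma\nabla u)=0$, and
\begin{equation}
\label{eq:corrector}
\int\gamma|\nabla w|^2\le\int\frac{(\gamma-1)^2}{\gamma}\,|\nabla u_0|^2 .
\end{equation}
The function $w$ continues harmonically across $\TT$, where it vanishes. If
$u_0$ has smooth boundary values $f$, the \emph{Dirichlet-to-Neumann map} is
defined by $\Lambda_\gamma f=\partial_r u$. Let $\Lambda_0$ be this map for
$\gamma\equiv1$; its kernel off the diagonal is $-K_0$. If $\tilde u_0$ is the
harmonic extension of $\tilde f$, then
\[
\int_\TT\tilde f\,(\Lambda_\gamma-\Lambda_0)f
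=\int(\gamma-1)\nabla u\cdot\nabla\tilde u_0 .
\]
By (\ref{eq:corrector}), the matrix of $\Lambda_\gamma-\Lambda_0$ in the
Fourier basis has entries $O(|jl|\rho^{|j|+|l|})$. So
$\Lambda_\gamma-\Lambda_0$ is an integral operator. We write its kernel as
$K_0-K_\gamma$, and call $K_\gamma$ the \emph{hitting kernel} of~$\gamma$. It is
admissible in the following sense. (For a related analyticity statement,
see~\cite{HPS}.)

\begin{definition}
\label{def:admissible}
A real symmetric kernel $K$ on $\TT\times\TT$ is \emph{admissible}, with
radius $\rho<1$, if
\[
K(x,y)=K_0(x,y)+\sum_{j,l\neq0}\kappa_{jl}\,x^jy^l,
\qquad \kappa_{jl}=O(r^{|j|+|l|})\ \text{ for every } r>\rho .
\]
We associate to $K$ the operator
$\Lambda f(x)=\Lambda_0f(x)-\int_\TT(K-K_0)(x,y)f(y)\,|dy|$.
\end{definition}

Thus a real symmetric $K$ is admissible, with some radius, exactly when
$K-K_0$ is real-analytic and has mean zero in each variable.

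\subsection*{Hitting matrices}
For an arc $B\subset\TT$ and a point $a\in\TT$ other than its endpoints, set
\[
X(a,B)=\begin{cases}
\phantom{-}\int_BK(a,y)\,|dy| & \text{if } a\notin B,\\[.05in]
-\int_{\TT\setminus B}K(a,y)\,|dy| & \text{if } a\in B.
\end{cases}
\]
In both cases $X(a,B)=-(\Lambda\mathbf 1_B)(a)$. The second line is the usual
convention for the diagonal of a Markov generator. Let $X_0$ be the same
quantity for~$K_0$.

\begin{definition}
\label{def:ratio}
A \emph{configuration of size $n$} consists of $2n+1$ distinct points of~$\TT$,
divided into $\ba=(a_1,\dots,a_n)$ and $\bb=(b_0,\dots,b_n)$. Number the $b_j$
counterclockwise, and let $B_j$ be the arc from $b_{j-1}$ to~$b_j$. The
\emph{normalized minor} of $K$ is
\[
\Theta(\ba,\bb)=\frac{\det\bigl(X(a_i,B_j)\bigr)_{i,j=1}^n}
{\det\bigl(X_0(a_i,B_j)\bigr)_{i,j=1}^n}\,.
\]
Its infimum over all configurations of size $n$ is denoted by $\theta_n$.
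\end{definition}

Another form of $\Theta$ will be useful. Let $A(b,a)$ be the primitive of
$(K-K_0)(b,a)$ with respect to $\arg b$ that has mean zero, and let $\cA$ be
the integral operator with kernel~$A$. Put
\begin{equation}
\label{eq:h}
h_a^0(b)=\frac{i}{2\pi}\,\frac{b+a}{b-a}
=\frac1{2\pi}\cot\frac{\arg b-\arg a}{2}\,,
\qquad h_a(b)=h_a^0(b)-A(b,a).
\end{equation}
Then $X(a,B_j)=h_a(b_{j-1})-h_a(b_j)$, and therefore
\begin{equation}
\label{eq:bordered}
\Theta(\ba,\bb)=
\frac{\det\bigl(1,h_{a_1}(b_j),\dots,h_{a_n}(b_j)\bigr)_{j=0}^n}
{\det\bigl(1,h^0_{a_1}(b_j),\dots,h^0_{a_n}(b_j)\bigr)_{j=0}^n}\,.
\end{equation}
In particular, $\Theta$ is symmetric in $b_0,\dots,b_n$. The denominator does
not vanish, because a nonzero rational function with at most $n$ poles cannot
have $n+1$ zeros.

\section{Total positivity and the characterization problem}
\label{sec:earlier}

The results recalled in this section are not needed in the proofs.

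Call a configuration \emph{separated} if $\ba$ and $\bb$ lie in two disjoint
arcs. With a suitable numbering, the matrix $(X(a_i,B_j))$ is then one of the
generalized hitting matrices of \cite[Section~7]{fomin}. For a Markov chain on
a planar network, Fomin identifies its determinant with the probability that
$n$ independent trajectories started at $a_1,\dots,a_n$ end in
$B_1,\dots,B_n$, each one avoiding the loop-erased part of its predecessor.
The resulting inequalities had been found for resistor networks by other
means, and for conductivities in~\cite{IM}. For networks, the determinants
attached to non-separated configurations have definite signs too. This is
best seen in the totally nonnegative Grassmannian \cite{postnikov, lam}.

In the discrete setting, signs are all that matters. A symmetric matrix with
zero row sums is the response matrix of a planar resistor network if and only
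if its circular minors have the right signs \cite{CGV, CIM}. In the continuum,
characterizations have been obtained for rotationally symmetric
conductivities~\cite{ingerman}, where the problem is one-dimensional, and for
Laplace--Beltrami operators \cite{HM, sharafutdinov}, where conformal
invariance leaves no unknown function in the interior. The latter class shows
that signs alone do not characterize the kernels $K_\gamma$.

\begin{example}
\label{ex:reparam}
Let $\eta$ be an orientation-preserving real-analytic diffeomorphism of~$\TT$
which is not a M\"obius map, and let
$K(x,y)=|\eta'(x)\eta'(y)|\,K_0(\eta(x),\eta(y))$. This kernel is admissible,
since $K-K_0$ is the mixed angular derivative of
$\frac1\pi\log\bigl|\frac{\eta(x)-\eta(y)}{x-y}\bigr|$. By Cauchy's formula,
$\det(X_0(a_i,B_j))$ equals
\[
\prod_{i<j}|a_i-a_j|\,\prod_{i<j}|b_i-b_j|\,\Big/\prod_{i,j}|a_i-b_j|
\]
times a factor that depends only on $n$ and on the cyclic order of the points.
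So all normalized minors of $K$ are positive. Choose $x,y$ with
$K(x,y)<K_0(x,y)$, and let $a_i\to x$ and $b_j\to y$. This gives
\[
\theta_n\le\bigl(K(x,y)/K_0(x,y)\bigr)^{n(n+1)/2}.
\]
By Theorem~\ref{th:energy} below, $K$ is not the hitting kernel of any
$\gamma\in\cG$.
\end{example}

\section{The nonlinear Fourier transform (after \cite{BC, sung, NRT})}
\label{sec:fourier}

Let $\db^{-1}$ denote convolution with $1/(\pi z)$. The first result we quote
is \cite[Theorem~1.1]{NRT}, combined with the Sobolev embeddings
$\dot H^{1/2}\subset L^4$ and $L^{4/3}\subset\dot H^{-1/2}$.

\begin{theorem}
\label{th:resolvent}
Let $Q\in L^2(\CC)$ and $h\in L^{4/3}(\CC)$. If $\psi\in L^4(\CC)$ satisfies
$\db\psi=Q\bar\psi+h$, then $\|\psi\|_4\le C\|h\|_{4/3}$, where $C$ depends
only on $\|Q\|_2$.
\end{theorem}

Put $\ee=\ee(z,k)=\exp(\bar k\bar z-kz)$, a function of modulus~$1$. For a
Schwartz function $q$ and $k\in\CC$, the system
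\begin{equation}
\label{eq:jost}
\partial_{\bar z}\mu=q\,\ee\,\bar\nu,\qquad
\partial_{\bar z}\nu=q\,\ee\,\bar\mu
\end{equation}
has a unique solution $(\mu_q,\nu_q)(z,k)$ that tends to $(1,0)$ as
$z\to\infty$. The \emph{nonlinear Fourier transform} of $q$ is
\[
\cS q(k)=\frac1\pi\int\overline{q(z)\,\ee(z,k)}\,\mu_q(z,k)\,dz .
\]
Thus $\nu_q(z,k)\sim\overline{\cS q(k)}/z$ as $z\to\infty$. Our normalization
differs from that of~\cite{NRT} by a rotation of $k$ and a unimodular constant.

\begin{theorem}
\label{th:fourier}
{\rm (a) \cite{BC, sung}} The map $\cS$ is an involution of the Schwartz
class, and
\[
\mu_{\cS q}(k,z)=\mu_q(z,k),\qquad
\nu_{\cS q}(k,z)=\ee(z,k)\,\overline{\nu_q(z,k)} .
\]

{\rm (b) \cite{NRT}} The map $\cS$ extends to a continuous, norm-preserving
involution of $L^2(\CC)$. The maps $q\mapsto\mu_q-1$ and $q\mapsto\nu_q$ extend
to continuous maps from $L^2(\CC)$ to $L^4(\CC\times\CC)$.
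\end{theorem}

The first half of (b) is \cite[Theorem~1.2]{NRT}. The second half follows from
the estimate $\|\db^{-1}(q\ee)\|_{L^4(\CC\times\CC)}\le C\|q\|_2$ of
\cite[Section~2]{NRT}: for each $k$, apply Theorem~\ref{th:resolvent} to
$\mu_q\pm\nu_q-1\mp\db^{-1}(q\ee)$, and to the difference of two such
functions. For $q\in L^2$, the equations (\ref{eq:jost}) then hold for almost
every~$k$.

We will also need a Liouville theorem. Let $\langle\,\cdot\,\rangle_R$ denote
the average over the disk $|k|<R$.

\begin{lemma}
\label{lem:liouville}
{\rm (a)} If $h\in L^2(\CC)$ is locally bounded, then
\begin{equation}
\label{eq:s}
s(k)=\frac1\pi\int h(\xi)\Bigl(\frac1{k-\xi}+\frac1\xi\Bigr)d\xi
\end{equation}
is continuous, $s(0)=0$, $\db s=h$, and
$\langle e^{2|s|}\rangle_R=O(R^\varepsilon)$ for every $\varepsilon>0$.

{\rm (b)} Let $Q\in L^2(\CC)$ be locally bounded, and let $m$ be a continuous
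solution of $\db m=Q\bar m$ with $m(0)=0$ and $\langle|m|^2\rangle_R=O(R)$.
Then $m=0$.
\end{lemma}

\begin{proof}
In (a), only the growth bound needs comment. The Beurling transform is an
isometry of $L^2$, so $\nabla s\in L^2$. By the Cauchy--Schwarz inequality, the
mean $s_R$ of $s$ over the circle $|k|=R$ is $O(\sqrt{\log R})$. By Trudinger's
inequality, which is scale invariant, $\langle e^{2|s-s_R|}\rangle_R$ is
bounded.

For (b), take $h=Q\bar m/m$, with $h=0$ where $m=0$. Then $me^{-s}$ is entire,
vanishes at~$0$, and satisfies
$\langle|me^{-s}|\rangle_R=O(R^{1/2+\varepsilon})$. So it is zero.
\end{proof}

\subsection*{The first-order equation and its reflection}
Let $\gamma=e^{2\varphi}\in\cG$, and let $u=u_0+w$ be a real solution as in
Section~\ref{sec:kernels}. It has a real \emph{conjugate} $v$, unique up to a
constant, such that $\gamma\,\db u+i\,\db v=0$. On $\TT$ we have
$\partial_\theta v=\partial_ru$. Both $u$ and $v$ lie in $W^{1,p}_{\rm loc}$
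for all $p<2$. Hence $\psi=e^\varphi u+ie^{-\varphi}v$ lies in
$L^4_{\rm loc}$, and the product rule gives
\begin{equation}
\label{eq:vekua}
\db\psi=(\db\varphi)\,\bar\psi .
\end{equation}

Given $b_0\in\TT$, identify $\DD$ with the upper half-plane by
$z\mapsto i(b_0+z)/(b_0-z)$, so that $b_0$ goes to~$\infty$. In the new
coordinate, define
\begin{equation}
\label{eq:Q}
Q=-\db\varphi\ \text{ for }\im z>0,\qquad Q(\bar z)=\overline{Q(z)};
\qquad\text{then}\quad\|Q\|_2^2=\pi E(\gamma).
\end{equation}
If a solution $\psi$ of (\ref{eq:vekua}) is purely imaginary on the boundary,
then $\chi=i\psi$ extends by $\chi(\bar z)=\overline{\chi(z)}$ to a solution of
$\db\chi=Q\bar\chi$ in the whole plane.

\begin{lemma}
\label{lem:trace}
If $\psi\in L^4$ solves {\rm (\ref{eq:vekua})} in a neighborhood of
$\overline\DD$, then $\partial_\theta\im\psi=\Lambda_\gamma\re\psi$ on~$\TT$.
\end{lemma}

\begin{proof}
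Let $u$ be the solution with boundary values $\re\psi$, and let $\psi'$ be the
corresponding solution of (\ref{eq:vekua}), with the constant in $v$ chosen so
that $\psi'(b_0)=\psi(b_0)$. The reflected function $\chi=i(\psi-\psi')$ is
$O(1/z)$ at infinity, so it lies in $L^4(\CC)$. It vanishes by
Theorem~\ref{th:resolvent}.
\end{proof}

\section{Minors of hitting matrices and energy}
\label{sec:energy}

In this section we prove that the minors of a hitting kernel are positive
with a polynomial margin, and we identify the exponent.

\begin{theorem}
\label{th:energy}
Let $\gamma\in\cG$, $K=K_\gamma$, and $E=E(\gamma)$.

{\rm (a)} There is a constant $C$ such that every configuration of size $n$
satisfies
\[
C^{-1}n^{-E}\le\Theta(\ba,\bb)\le Cn^{E}.
\]

{\rm (b)} Let $I,J\subset\TT$ be disjoint closed arcs. Then
$\Theta(\ba,\bb)=n^{-E+o(1)}$ as $n\to\infty$, uniformly over the
configurations with $\ba\subset I$ and $\bb\subset J$. If $\gamma$ is smooth,
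then $n^E\,\Theta(\ba,\bb)$ stays between two positive constants for these
configurations.
\end{theorem}

In Fomin's interpretation, part (b) says that an inhomogeneity lowers the
chance that $n$ trajectories cross the disk, each avoiding the loop erasure of
the previous one, by a factor $n^{-E+o(1)}$. The exponent does not depend on
the positions of the endpoints.

\begin{proof}
Constants in this proof do not depend on $n$ or on the configuration.

\emph{Step 1: passing to the half-plane.}
Send $b_0$ to $\infty$ and define $Q$ by (\ref{eq:Q}). Let $y_j$ and $x_j$ be
the images of $a_j$ and $b_j$, for $1\le j\le n$. Fix a closed disk centered
at~$0$, contained in $\DD$, with the support of $\varphi$ in its interior. Let
$\Sigma$ be the union of the image of this disk and its mirror image. The set
$\Sigma$ does not depend on $b_0$ and does not meet~$\RR$.

Let $u_0$ be the Poisson kernel of $\DD$ with pole at $a$, and let $y$ be the
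image of~$a$. The conjugate of $u=u_0+w$ has boundary values
$h_a+\text{const}$; we choose the constant so that it vanishes at~$b_0$. The
reflected function $\chi$ has a simple pole at~$y$, whose residue is real and
independent of~$\gamma$. Dividing by this residue, we obtain a function
$\Gamma(z,y)$ with
\[
\Gamma(\,\cdot\,,y)=c_y+\db^{-1}\bigl(Q\,\varkappa\Gamma(\,\cdot\,,y)\bigr),
\qquad c_y(z)=\frac1{z-y}\,,
\]
where $\varkappa f(z)=f(\bar z)$. Note that $\varkappa$ is complex-linear. By
(\ref{eq:bordered}),
\[
\Theta=\det\bigl(\Gamma(x_i,y_j)\bigr)\big/\det M,\qquad M_{ij}=\frac1{x_i-y_j}\,.
\]

\emph{Step 2: an operator on $L^2(\Sigma)$.}
Write $Q=Q_1Q_2$ with $Q_2=|Q|^{1/2}=|Q_1|$, and let
$G=G_Q=Q_2\,\varkappa\,\db^{-1}Q_1$. Its kernel is
\[
G(z,w)=\frac{Q_2(z)Q_1(w)}{\pi(\bar z-w)}\,.
\]
Cwikel's inequality~\cite{cwikel} bounds the weak Schatten $4$-norm of
$f\,|\nabla|^{-1/2}$ on $L^2(\CC)$ by a constant times $\|f\|_4$. Up to unitary
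factors and a constant, $G$ is a product of one such operator and the adjoint
of another. Hence its Schatten $3$-norm is at most $C\|Q\|_2$.

We claim that $\|(I-G)^{-1}\|$ is bounded in terms of $\|Q\|_2$ alone. Suppose
that $f-Gf=h$, and let $\psi=\db^{-1}(Q_1f)\in L^4$. Then
$\db\psi=Q\varkappa\psi+Q_1h$. The antilinear involution
$\psi\mapsto\overline{\varkappa\psi}$ commutes with $\db$ and with
$Q\varkappa$. Write $\psi=\psi'+i\psi''$, where $\psi'$ and $\psi''$ are fixed
by it, and decompose $Q_1h$ in the same way. On fixed functions $\varkappa$ acts
as complex conjugation, so Theorem~\ref{th:resolvent} applies to $\psi'$
and~$\psi''$. It gives $\|\psi\|_4\le C\|h\|_2$, and then
$\|f\|_2\le\|h\|_2+\|Q_2\varkappa\psi\|_2\le C\|h\|_2$. As $G$ is compact, the
claim follows.

The eigenvalues of $G$ therefore satisfy $|1-\lambda_j|\ge1/C$ and
$\sum|\lambda_j|^3\le C$. For the regularized determinant
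$\det_3(I-G)=\prod(1-\lambda_j)e^{\lambda_j+\lambda_j^2/2}$ (see
\cite[Chapter~9]{simon}), we conclude that
\begin{equation}
\label{eq:det3}
\bigl|\log|{\det}_3(I-G_Q)|\bigr|\le C(\|Q\|_2).
\end{equation}
This holds for every $Q\in L^2(\Sigma)$ with $Q(\bar z)=\overline{Q(z)}$.

\emph{Step 3: the minor as a relative determinant.}
We have
\[
\Gamma(x,y)=\frac1{x-y}
+\int\frac{Q_1(w)}{\pi(x-w)}\,\bigl[(I-G)^{-1}Q_2\varkappa c_y\bigr](w)\,dw .
\]
Put $R(z)=\prod_j(z-x_j)/(z-y_j)$. Cauchy's determinant formula gives the
Schur complement
\[
\frac1{z-w}-\sum_{i,j}\frac{(M^{-1})_{ji}}{(z-y_j)(x_i-w)}
=\frac1{z-w}\,\frac{R(z)}{R(w)}\,.
\]
Using the identity $\det(I+YZ)=\det(I+ZY)$, we obtain
\begin{equation}
\label{eq:relative}
\Theta=\det\bigl((I-G)^{-1}(I-G')\bigr),\qquad
G'(z,w)=G(z,w)\,\frac{R(\bar z)}{R(w)}\,,
\end{equation}
where $G'-G$ has rank at most~$n$. Conjugation by the function $R(\bar z)$
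shows that $G'$ is similar to $G_{\omega Q}$, where $\omega=\bar R/R$. Since
$|\omega|=1$ and $\omega(\bar z)=\overline{\omega(z)}$, the bound
(\ref{eq:det3}) applies to $G'$ with the same constant. Moreover,
\begin{equation}
\label{eq:three-factors}
\Theta=\frac{\det_3(I-G')}{\det_3(I-G)}\,
\exp\Bigl(-\tr(G'-G)-\tfrac12\tr(G'^2-G^2)\Bigr).
\end{equation}
This is immediate when $G$ has finite rank, and follows in general by
approximating $G$ with $G'-G$ held fixed.

The right-hand side of (\ref{eq:relative}) is a continuous real function of
$(x_1,\dots,x_n,y_1,\dots,y_n)\in\RR^{2n}$. It never vanishes, by
(\ref{eq:three-factors}), and it equals $1$ when $x_j=y_j$ for all~$j$. Hence
$\Theta>0$.

\emph{Step 4: the two traces.}
Since $G'-G$ has finite rank, the traces are the integrals of the
corresponding kernels. The first one is
\[
\tr(G'-G)=\int\frac{Q(z)(\omega(z)-1)}{\pi(\bar z-z)}\,dz=O(1).
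\]
In the second one we replace $w$ by $\bar w$, and arrive at
\[
\log\Theta=\frac1{2\pi^2}\iint
\frac{Q(z)\overline{Q(w)}\,\bigl(\omega(z)\overline{\omega(w)}-1\bigr)}
{|z-w|^2}\,dz\,dw+O(1).
\]
On $\Sigma$ we have $|R'/R|\le Cn$, so
$|\omega(z)-\omega(w)|\le\min(2,Cn|z-w|)$. The function
\[
\min(2,Cn|\zeta|)\Bigl(\frac1{|\zeta|^2}-\frac1{|\zeta|^2+n^{-2}}\Bigr)
\]
has a finite integral over $\CC$ that does not depend on~$n$. So we may add
$n^{-2}$ to the denominator at the cost of $O(1)$:
\begin{equation}
\label{eq:log-theta}
\log\Theta=\frac{\cB_n(\omega Q)-\cB_n(Q)}{2\pi^2}+O(1),\qquad
\cB_n(f)=\iint\frac{f(z)\overline{f(w)}}{|z-w|^2+n^{-2}}\,dz\,dw .
\end{equation}
The kernel of $\cB_n$ is a positive mixture of Gaussians. Together with
Young's inequality, this gives
\begin{equation}
\label{eq:B-bound}
0\le\cB_n(f)\le(2\pi\log n+C)\|f\|_2^2\qquad\text{for }f\in L^2(\Sigma).
\end{equation}
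Part (a) follows from (\ref{eq:Q}), (\ref{eq:log-theta}) and
(\ref{eq:B-bound}).

\emph{Step 5: separated configurations.}
In the disk coordinate, $R$ is a constant multiple of
$\prod_{j=1}^n(z-b_j)/(z-a_j)$. At $z=0$, the quantity $|R'/R|/n$ is the distance
between the barycenters of $a_1,\dots,a_n$ and of $b_1,\dots,b_n$. It is
bounded below, because the convex hulls of $I$ and $J$ are disjoint. Applying
automorphisms of the disk, we get $|R'/R|\ge cn$ on all of~$\Sigma$. Thus
$\omega=e^{i\vartheta}$ with $|\nabla\vartheta|\ge cn$ and
$|\nabla^2\vartheta|\le Cn$.

Suppose first that $\varphi$ is smooth. Then
$\cB_n(Q)=2\pi\|Q\|_2^2\log n+O(1)$. One integration by parts shows that the
Fourier transform of $\omega Q$ is $O(1/n)$ for $|\xi|\le cn/2$. The Fourier
transform of $(|\zeta|^2+n^{-2})^{-1}$ is at most $C(1+\log^+(n/|\xi|))$.
Hence $\cB_n(\omega Q)=O(1)$, and $\log\Theta=-E\log n+O(1)$.

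In general, approximate $\varphi$ in $H^1$ by smooth functions. Since
$\cB_n^{1/2}$ is a seminorm satisfying (\ref{eq:B-bound}), we obtain
$\cB_n(Q)=(2\pi\|Q\|_2^2+o(1))\log n$ and $\cB_n(\omega Q)=o(\log n)$,
uniformly in the configuration. This proves~(b).
\end{proof}

\section{Averages of minors}
\label{sec:averages}

Throughout this section, $K$ is any admissible kernel with radius~$\rho$. We do
not assume that it comes from a conductivity.

Let $H^2$ be the Hardy space of $\DD$, viewed as a real Hilbert space. Let
$P_+$ be the projection of a Laurent series onto its nonnegative powers, and
let $P_-=I-P_+$. For $f\in H^2$, put $Sf=-i\cA(\re f)$. The space
\[
W=\{f+Sf: f\in H^2\}
\]
consists of those $F\in L^2(\TT)$ for which
$\partial_\theta\im F=\Lambda\re F$. For $g$ holomorphic near $\overline\DD$,
define
\[
\Pi_g=e^gP_+e^{-g},\qquad \tau(g)=\det(I+\Pi_gS),
\]
the determinant being that of a real-linear operator on~$H^2$.

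The function $Sf$ is holomorphic in $\rho<|z|<1/\rho$. By
Definition~\ref{def:admissible}, it depends continuously on the restriction of
$f$ to any disk $|z|\le r$ with $r>\rho$. So for $\rho<r\le1$, the same formula
on the Hardy space of this smaller disk defines $\tau(g)$ for $g$ holomorphic
near $|z|\le r$. The result does not depend on $r$, by the identity
$\det(I+YZ)=\det(I+ZY)$. It is continuous under uniform convergence of $g$ on
$|z|\le r$.

\begin{theorem}
\label{th:average}
For every $R_0>1$ there are constants $C$ and $\delta<1$ with the following
property. Let $g$ be holomorphic on $|z|\le R_0$, and put $M=1+\max|g|$. Let
$\ba$ consist of the $n$-th roots of unity, and let $\bb\in\TT^{n+1}$ be random
with density proportional to
\[
\prod_{i<j}|b_i-b_j|^2\,\prod_j|e^{-g(b_j)}|^2 .
\]
Then
\[
\bigl|\mathbb E\,\Theta(\ba,\bb)-\tau(g)\bigr|\le e^{CM^2}\delta^n .
\]
\end{theorem}

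The rate is what matters here. It shows that $\tau(g)$ is already determined,
with great accuracy, by minors whose size is polynomial in~$M$.

\begin{proof}
Let $\mathcal P_n$ be the space of complex polynomials of degree at most~$n$.
For $P\in\mathcal P_n$, a comparison of residues gives
\[
\frac{P(b)}{b^n-1}=\text{const}-\frac{\pi i}{n}\sum_{j=1}^nP(a_j)\,h^0_{a_j}(b).
\]
Replace each $h^0_{a_j}$ by $h_{a_j}$, and multiply by $b^n-1$. This turns $P$
into
\[
LP=P+\tfrac i2(b^n-1)\cA_nP,\qquad
\cA_nf(b)=\frac{2\pi}n\sum_{j=1}^nA(b,a_j)f(a_j).
\]
By (\ref{eq:bordered}), $\Theta=\det(LP_l(b_j))/\det(P_l(b_j))$ for any basis
$P_0,\dots,P_n$ of~$\mathcal P_n$. Take a basis that is orthonormal for the
weight $|e^{-g}|^2$ on $\TT$, and let $\Pi^n$ be the orthogonal projection onto
$\mathcal P_n$ for this weight. The density of $\bb$ is proportional to
$|\det(P_l(b_j))|^2\prod|e^{-g(b_j)}|^2$. So Andr\'eief's identity, the integral
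form of the Cauchy--Binet formula, gives
\[
\mathbb E\,\Theta=\det\bigl(\Pi^nL|_{\mathcal P_n}\bigr)
=\det\bigl(I+\tfrac i2\cA_n\Pi^n(b^n-1)\bigr).
\]
The antiunitary map $f\mapsto b^n\bar f$ preserves $\mathcal P_n$. Hence
$\Pi^n(b^nf)=b^n\overline{\Pi^nf}$ for real~$f$. Since $\cA_n$ only uses
values at points where $b^n=1$, we get the first of the formulas
\[
\mathbb E\,\Theta=\det(I+Y_n),\quad Y_n=\cA_n\im\Pi^n;\qquad
\tau(g)=\det(I+Y),\quad Y=\cA\im\Pi_g .
\]
Both operators act on real functions. The second formula is obtained by
cyclically permuting the factors of $\Pi_gS=-i\Pi_g\cA\re$.

It remains to compare $Y_n$ and $Y$. Decrease $R_0$ so that $R_0^2<1/\rho$. Let
$\cH$ and $\cH'$ be the spaces of real functions on $\TT$ with squared norms
$\sum|\hat f(j)|^2R_0^{2|j|}$ and $\sum|\hat f(j)|^2R_0^{4|j|}$. Take
$f\in\cH$ of norm~$1$, and put $p=\Pi_gf$. The norm of $p$ in the Hardy space
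of $|z|<R_0$ is at most $Ce^{2M}$. Its Taylor polynomial $p_n\in\mathcal P_n$
therefore satisfies $|p-p_n|\le Ce^{2M}R_0^{-n}$ on~$\TT$. The function
$f-p=e^gP_-(e^{-g}f)$ is orthogonal to all polynomials for our weight. Hence
$\Pi^nf-p_n=\Pi^n(p-p_n)$ is a polynomial of degree at most $n$ whose
unweighted $L^2$ norm is at most $Ce^{4M}R_0^{-n}$. It follows that
\[
\max_\TT|\Pi^nf-p|\le C\sqrt n\,e^{4M}R_0^{-n}.
\]
Next, $\cA_n\im p$ is a Riemann sum for $\cA\im p$. The integrand
$a\mapsto A(\cdot,a)\im p(a)$ extends to an annulus
$R_0^{-1/2}\le|a|\le R_0^{1/2}$ as a holomorphic function with values in the
complexification of $\cH'$, of norm at most $Ce^{2M}$. So the error of the
Riemann sum is at most $Ce^{2M}R_0^{-n/2}$. Altogether,
\[
\|Y\|_{\cH\to\cH'}\le Ce^{2M},\qquad
\|Y_n-Y\|_{\cH\to\cH'}\le Ce^{4M}R_0^{-n/2}.
\]

The singular values of the inclusion $\cH'\subset\cH$ decay geometrically.
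Hence an operator $Z:\cH\to\cH'$ of norm at most $Ce^{4M}$ satisfies
\[
|\det(I+Z)|\le\prod_{j\in\mathbb Z}\bigl(1+Ce^{4M}R_0^{-|j|}\bigr)\le e^{C'M^2}.
\]
After complexifying, apply this to $Z=Y+\zeta(Y_n-Y)$ with
$|\zeta|\le R_0^{n/2}$. The Schwarz lemma bounds the difference between the
values at $\zeta=1$ and $\zeta=0$ by $2e^{C'M^2}R_0^{-n/2}$.
\end{proof}

\begin{corollary}
\label{cor:tau-lower}
Suppose that, for some $C_0$, we have $\theta_n\ge n^{-C_0}$ for infinitely
many~$n$. Then:

{\rm (a)} $\tau(g)>0$ for every $g$ holomorphic near $\overline\DD$;

{\rm (b)} for every such $g$ there are a constant $C$ and a sequence
$R_j\to\infty$ such that $\tau(g+kz)\ge R_j^{-C}$ whenever $|k|\le R_j$;

{\rm (c)} $\tau(g)\ge0$ for every $g$ holomorphic near a disk $|z|\le r$ with
$r>\rho$.
\end{corollary}

\begin{proof}
For large $n$ as in the hypothesis, Theorem~\ref{th:average} gives
$\tau(g)\ge\frac12n^{-C_0}$ whenever $M\le c\sqrt n$. This proves (a) and~(b).
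For (c), approximate $g$ by its Taylor polynomials.
\end{proof}

Where $\tau$ does not vanish, the space $W$ contains exponentially growing
functions. We now record their properties.

\begin{lemma}
\label{lem:waves}
Let $g_0$ be holomorphic near $\overline\DD$, write $g=g_0+kz$, and suppose
that $\tau(g)>0$ for all $k\in\CC$. Then for all $k,c\in\CC$ there is a unique
$F=F(\,\cdot\,,k;c)\in W$ with $P_+(e^{-g}F)=c$. It has the form
\[
F=e^g(c\mu+\bar c\nu),\qquad
\mu=1+\frac{\alpha(k)}z+\cdots,\qquad\nu=\frac{\beta(k)}z+\cdots,
\]
where $\mu(z,k)$ and $\nu(z,k)$ are holomorphic in $\rho<|z|\le\infty$ and
smooth in~$k$. Moreover,
\begin{gather}
\label{eq:dbar-k}
\partial_{\bar k}\mu=\bar\beta\nu,\qquad\partial_k\nu+z\nu=\beta\mu,\\
\label{eq:laplacian}
\partial_k\partial_{\bar k}\log\tau(g)=-|\beta|^2,\\
\label{eq:shift}
\frac{\tau\bigl(g+\log(1-z/w)\bigr)}{\tau(g)}=|\mu(w,k)|^2-|\nu(w,k)|^2
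\qquad\text{for }|w|>\rho .
\end{gather}
\end{lemma}

\begin{proof}
For $F=f+Sf$, the condition $P_+(e^{-g}F)=c$ reads $(I+\Pi_gS)f=ce^g$. This
equation has a unique solution $f_c$, which is real-linear in $c$ and smooth
in~$k$. Then
\begin{equation}
\label{eq:minus-part}
e^{-g}F=c+P_-(e^{-g}Sf_c)
\end{equation}
has the stated form.

Write $k=k_1+ik_2$. The function
$\frac12\bigl(\partial_{k_1}F(\,\cdot\,,k;c)+\partial_{k_2}F(\,\cdot\,,k;ic)\bigr)$
belongs to $W$ and equals
$e^g\bigl(c\,\partial_{\bar k}\mu+\bar c\,(\partial_k\nu+z\nu)\bigr)$. The
factor after $e^g$ takes the value $\bar c\beta$ at $z=\infty$. By uniqueness
the function is $F(\,\cdot\,,k;\bar c\beta)$, which proves (\ref{eq:dbar-k}).

Let $[f]_{-1}$ denote the coefficient of $1/z$. Since
$zP_+f-P_+(zf)=-[f]_{-1}$, the derivative of $\Pi_gf$ with respect to $k$ in the
direction $\varepsilon\in\CC$ is $-\varepsilon e^g[e^{-g}f]_{-1}$. By
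(\ref{eq:minus-part}), the derivative of $\log\tau(g)$ in this direction is the
trace of the real-linear map $c\mapsto-\varepsilon(c\alpha+\bar c\beta)$, namely
$-2\re(\varepsilon\alpha)$. Thus $\partial_k\log\tau(g)=-\alpha$. By
(\ref{eq:dbar-k}) we have $\partial_{\bar k}\alpha=|\beta|^2$, and
(\ref{eq:laplacian}) follows.

Finally, let $g'=g+\log(1-z/w)$, and work on a circle of radius
$r\in(\rho,\min(1,|w|))$. The operator $\Pi_{g'}$ projects onto the Hardy space
along the functions $e^gm$ with $m$ holomorphic in $r<|z|\le\infty$ and $m(w)=0$.
Therefore
\[
\Pi_{g'}f=\Pi_gf+e^g\cdot\bigl(P_-(e^{-g}f)\bigr)(w).
\]
By (\ref{eq:minus-part}), the ratio $\tau(g')/\tau(g)$ is the determinant of
the real-linear map $c\mapsto c\mu(w,k)+\bar c\nu(w,k)$. This is
(\ref{eq:shift}).
\end{proof}

\section{Characterization of hitting kernels}
\label{sec:main}

We can now prove the converse of Theorem~\ref{th:energy}.

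\begin{theorem}
\label{th:main}
Let $0<\rho<1$. For a kernel $K$ on $\TT\times\TT$, the following are
equivalent:
\begin{itemize}
\item[(i)] $K=K_\gamma$ for some $\gamma\in\cG_\rho$;
\item[(ii)] $K$ is admissible with radius $\rho$, and there are $c,C>0$ such
that $\theta_n\ge cn^{-C}$ for all~$n$;
\item[(iii)] $K$ is admissible with radius $\rho$, and there is $C$ such that
$\theta_n\ge n^{-C}$ for infinitely many~$n$.
\end{itemize}
In that case $\gamma$ is unique, and {\rm (\ref{eq:sum-rule})} holds.
\end{theorem}

Two consequences are worth noting before the proof. First, there is a
dichotomy: for an admissible kernel with positive minors, either
$\theta_n=n^{-E+o(1)}$ for a finite $E$, or $\theta_n$ decays faster than every
power of~$n$. Second, a polynomial lower bound for the normalized minors
forces a polynomial upper bound, by Theorem~\ref{th:energy}(a).

\begin{proof}
The implication (i)$\Rightarrow$(ii) and formula (\ref{eq:sum-rule}) follow
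from Theorem~\ref{th:energy}, and (ii)$\Rightarrow$(iii) is trivial. Assume~(iii).
By Corollary~\ref{cor:tau-lower}(a), Lemma~\ref{lem:waves} applies to every
$g_0$. From now on, $F,\mu,\nu,\beta$ refer to $g_0=0$. Since $S$ annihilates
constants, $\mu(z,0)=1$ and $\nu(z,0)=0$.

\emph{Step 1: $\beta$ is square integrable.}
By (\ref{eq:laplacian}) and Jensen's formula,
\[
\frac2\pi\int_{|k|<R}|\beta(k)|^2\log\frac R{|k|}\,dk
=\log\tau(0)-\frac1{2\pi}\int_0^{2\pi}\log\tau(Re^{it}z)\,dt .
\]
By Corollary~\ref{cor:tau-lower}(b), the right-hand side is $O(\log R)$ along a
sequence $R\to\infty$. Dividing by $\log R$ and using Fatou's lemma, we get
$\beta\in L^2(\CC)$.

\emph{Step 2: $\mu$ and $\nu$ grow slowly in $k$.}
Corollary~\ref{cor:tau-lower}(c) and (\ref{eq:shift}) give $|\nu|\le|\mu|$ for
$|z|>\rho$. Hence $\nu/\mu$ is holomorphic there, and $|\nu/\mu|\le\rho/|z|$ by
the Schwarz lemma. Define $s(z,\cdot)$ by (\ref{eq:s}), with
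$h=\bar\beta\cdot(\nu/\mu)(z,\cdot)$. Then $s$ is holomorphic in~$z$. By
(\ref{eq:dbar-k}), the function $H=\mu e^{-s}$ is entire in $k$, and
$H(z,0)=1$.

Fix $w$ with $|w|>1$. The functions
\[
k\mapsto\log\tau(kz),\qquad k\mapsto\log\tau\bigl(kz+\log(1-z/w)\bigr)
\]
are finite, and superharmonic by (\ref{eq:laplacian}). The proof of
Corollary~\ref{cor:tau-lower}(b) gives a single sequence $R_j\to\infty$ such
that both are at least $-C\log R_j$ on $|k|\le R_j$. Their averages over these
disks are bounded above by their values at~$0$. So the averages of their
absolute values are $O(\log R_j)$. By (\ref{eq:shift}), their difference is
$2\log|\mu(w,k)|+O(1)$. Together with Lemma~\ref{lem:liouville}(a), this shows
that the harmonic function $\log|H(w,\cdot)|$ satisfies
$\langle|\log|H||\rangle_{R_j}=O(\log R_j)$. It is therefore constant, and
$H(w,\cdot)=1$.

Thus $\mu=e^s$ for $|z|>1$, and by analytic continuation for $|z|>\rho$. Put
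$m_\pm=\mu\pm\ee\,\bar\nu$. For each $z$ with $|z|>\rho$, equations
(\ref{eq:dbar-k}) and Lemma~\ref{lem:liouville}(a) give
\begin{equation}
\label{eq:m}
\partial_{\bar k}m_\pm=\pm\bar\beta\,\ee\,\overline{m_\pm},\qquad
m_\pm(z,0)=1,\qquad\langle|m_\pm|^2\rangle_R=O(R^\varepsilon).
\end{equation}

\emph{Step 3: construction of $\gamma$.}
Since $\Lambda$ is symmetric, $\im\oint_\TT F\,d\tilde F=0$ for smooth
$F,\tilde F\in W$. Apply this to $F(\,\cdot\,,k;c)$ and
$F(\,\cdot\,,-k;\tilde c)$. Computing the residue at infinity, we find
\[
\re\Bigl[k\Bigl(c\tilde c\,\bigl(\alpha(k)+\alpha(-k)\bigr)
+\bar c\tilde c\,\beta(k)+c\bar{\tilde c}\,\beta(-k)\Bigr)\Bigr]=0
\]
for all $c,\tilde c\in\CC$. Hence
\begin{equation}
\label{eq:symmetry}
\bar k\,\overline{\beta(-k)}=-k\,\beta(k).
\end{equation}

Let $q=\cS\bar\beta\in L^2(\CC)$. Multiplying $\beta$ by radial cutoffs with
values in $[0,1]$, we obtain $\beta_j\in C_c^\infty(\CC\setminus\{0\})$ which
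satisfy (\ref{eq:symmetry}) and tend to $\beta$ in $L^2$ and almost everywhere.
By Theorem~\ref{th:fourier}, the Schwartz functions $q_j=\cS\bar\beta_j$ tend to
$q$ in~$L^2$. By the same theorem, the functions
$m^j_\pm=\mu_{q_j}\pm\ee\,\bar\nu_{q_j}$ solve the differential equation in
(\ref{eq:m}) with $\beta_j$ in place of $\beta$, and tend to $1$ as
$k\to\infty$.

Fix $z$ and two signs $\epsilon,\epsilon'$, and let
$p(k)=m^j_\epsilon(z,k)\,m^j_{\epsilon'}(z,-k)$. By (\ref{eq:symmetry}),
\[
\frac{\partial_{\bar k}p}k=\epsilon U+\epsilon'\bar U,\qquad
U=\frac1k\,\overline{\beta_j(k)}\,\ee(z,k)\,
\overline{m^j_\epsilon(z,k)}\,m^j_{\epsilon'}(z,-k).
\]
The Cauchy--Pompeiu formula gives
$p(0)=1-\frac1\pi\int(\epsilon U+\epsilon'\bar U)$. Therefore the squares of
$m^j_\pm(z,0)$ are real, and $\re\bigl(m^j_+(z,0)\,m^j_-(z,0)\bigr)=1$. In
particular, these two functions of $z$ do not vanish. They are continuous and
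tend to $1$ as $z\to\infty$, so they are positive and their product is~$1$. We
can thus write
\[
m^j_\pm(z,0)=e^{\pm\varphi_j(z)}
\]
with $\varphi_j$ real. At $k=0$ we then have $\mu_{q_j}=\cosh\varphi_j$ and
$\nu_{q_j}=\sinh\varphi_j$, and (\ref{eq:jost}) gives $q_j=\db\varphi_j$.

Let $m^*_\pm=\mu_q\pm\ee\,\bar\nu_q$. By Theorem~\ref{th:fourier}(b), after
passing to a subsequence, $m^j_\pm(z,\cdot)-1\to m^*_\pm(z,\cdot)-1$ in
$L^4(\CC)$ for almost every~$z$. For these $z$, the limit solves the
differential equation in (\ref{eq:m}). The $\beta_j$ are locally uniformly
bounded, so the $\bar k$-derivatives converge in $L^4_{\rm loc}$, and the
convergence is locally uniform in~$k$. Taking $k=0$, we see that $\varphi_j$
converges almost everywhere to a finite limit $\varphi$, and
\[
m^*_\pm(z,0)=e^{\pm\varphi(z)} .
\]
The $\varphi_j$ are real and $\db\varphi_j\to q$, so $\nabla\varphi_j$ converges
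in~$L^2$. By the Poincar\'e inequality, $\varphi\in H^1_{\rm loc}$ and
$\db\varphi=q$. Put $\gamma=e^{2\varphi}$.

\emph{Step 4: $\gamma=1$ for $|z|>\rho$.}
For almost every such $z$, the function $m_\pm-e^{\mp\varphi(z)}m^*_\pm$ of $k$
satisfies the hypotheses of Lemma~\ref{lem:liouville}(b), by (\ref{eq:m}).
Hence
\begin{equation}
\label{eq:proportional}
m_\pm=e^{\mp\varphi}m^*_\pm\qquad\text{for }|z|>\rho .
\end{equation}
Since $m^*_\pm-1\in L^4(\CC\times\CC)$, there is a sequence $k_l\to\infty$ along
which $m_\pm(z,k_l)\to e^{\mp\varphi(z)}$ for almost every $z$ with $|z|>\rho$.
Along this sequence $\mu\to\cosh\varphi$ and $\ee\,\bar\nu\to-\sinh\varphi$, so
\[
\overline{\ee(z,k_l)}\;\frac{\nu(z,k_l)}{\mu(z,k_l)}\longrightarrow-\tanh\varphi(z)
\]
boundedly almost everywhere. The quotients $\nu/\mu$ are holomorphic and
bounded by~$1$, so a subsequence of them converges locally uniformly. By the
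Riemann--Lebesgue lemma, the left-hand side then tends weakly to~$0$. Therefore
$\varphi=0$ for $|z|>\rho$, that is, $\gamma\in\cG_\rho$.

\emph{Step 5: $K_\gamma=K$.}
By (\ref{eq:proportional}), we now have $\mu=\mu_q$ and $\nu=\nu_q$ for
$|z|>\rho$. By (\ref{eq:jost}), for almost every $k$ the function
$e^{kz}(c\mu_q+\bar c\nu_q)$ is an $L^4_{\rm loc}$ solution of
(\ref{eq:vekua}), and it equals $F(\,\cdot\,,k;c)$ near~$\TT$. By
Lemma~\ref{lem:trace}, $F(\,\cdot\,,k;c)$ lies in the closed subspace
\[
W'=\{F\in W:\ \partial_\theta\im F=\Lambda_\gamma\re F\}.
\]
By continuity this holds for all $k$, so $W'$ also contains the derivatives
$\partial_{k_1}^lF(\,\cdot\,,0;c)$. The image of such a derivative under $P_+$
is $cz^l$ plus a polynomial of lower degree. Hence $P_+W'$ contains all
polynomials. Since $\tau(0)\neq0$, the map $P_+:W\to H^2$ is an isomorphism.
Thus $W'=W$, and $\Lambda_\gamma=\Lambda$. This proves~(i).

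\emph{Uniqueness.}
This is known from \cite{NRT}, but it takes only a few lines. Suppose that
$K=K_{\tilde\gamma}$ with $\tilde\gamma=e^{2\tilde\varphi}\in\cG$, and let
$\tilde q=\db\tilde\varphi$. By Lemma~\ref{lem:trace}, the function
$e^{kz}(c\mu_{\tilde q}+\bar c\nu_{\tilde q})$ belongs to $W$ for almost
every~$k$, so it equals $F(\,\cdot\,,k;c)$. The coefficient of $1/z$ in
$\nu_{\tilde q}$ is $\overline{\cS\tilde q}$, as one sees by approximating
$\tilde q$ by functions in $C_c^\infty(\DD)$. Hence $\cS\tilde q=\bar\beta$,
which gives $\tilde q=q$ and $\tilde\varphi=\varphi$.
\end{proof}

\subsection*{Smooth conductivities}
Smoothness can also be read off from the minors. By Theorem~\ref{th:average},
\[
t(k):=\tau(kz)=\lim_{n\to\infty}\mathbb E\,\Theta(\ba,\bb),
\]
where $\ba$ consists of the $n$-th roots of unity, and $\bb$ is the spectrum of
a random unitary matrix $V$ of size $n+1$ whose density with respect to Haar
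measure is proportional to $\exp(-2\re(k\tr V))$.

\begin{corollary}
\label{cor:smooth}
A kernel $K$ is the hitting kernel of a smooth positive conductivity equal to
$1$ near $\TT$ if and only if
\begin{itemize}
\item $K$ is admissible;
\item $\theta_n\ge cn^{-C}$ for some $c,C>0$ and all $n$; and
\item $\partial_k\partial_{\bar k}\log t(k)=O(|k|^{-N})$ as $k\to\infty$, for
every~$N$.
\end{itemize}
\end{corollary}

\begin{proof}
By Theorem~\ref{th:main}, we may assume that $K=K_\gamma$ with
$\gamma=e^{2\varphi}\in\cG$, and then $\bar\beta=\cS(\db\varphi)$. By
(\ref{eq:laplacian}), the third condition says that $\beta$ decreases rapidly.
If $\varphi$ is smooth, this follows from Theorem~\ref{th:fourier}(a).

Conversely, suppose that $\beta$ decreases rapidly. On the space of continuous
functions of $k\in\CC\cup\{\infty\}$, consider the real-linear operator
$T_zm=\db^{-1}(\bar\beta\,\ee(z,\cdot)\,\bar m)$. It is compact and depends
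smoothly on~$z$. Its range consists of functions that are $O(1/k)$, and hence
lie in~$L^4$. By Theorem~\ref{th:resolvent}, $I-T_z$ is invertible, and
$m^*_+(z,\cdot)=(I-T_z)^{-1}1$ for almost every~$z$. Hence
$e^{\varphi(z)}=m^*_+(z,0)$ agrees almost everywhere with a smooth function.
The same holds for $e^{-\varphi}=m^*_-(\,\cdot\,,0)$, so $\gamma$ is smooth and
positive.
\end{proof}

We end with three questions that our method does not answer.
Theorem~\ref{th:energy}(b) computes the energy from separated configurations
alone, whereas Theorem~\ref{th:average} averages over configurations in which
$\ba$ and $\bb$ are intermingled. Do the separated ones suffice in
Theorem~\ref{th:main}? Is there a version for conductivities of finite energy
that are not constant near the boundary? And can bounded measurable
conductivities, whose energy is in general infinite, be recognized from the
size of their minors?

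\begin{thebibliography}{99}

\bibitem{AP}
K.~Astala and L.~P\"aiv\"arinta,
Calder\'on's inverse conductivity problem in the plane,
\emph{Ann. of Math.} \textbf{163} (2006), 265--299.

\bibitem{BC}
R.~Beals and R.~R.~Coifman,
Linear spectral problems, non-linear equations and the $\bar\partial$-method,
\emph{Inverse Problems} \textbf{5} (1989), 87--130.

\bibitem{CGV}
Y.~Colin de Verdi\`ere, I.~Gitler, and D.~Vertigan,
R\'eseaux \'electriques planaires~II,
\emph{Comment. Math. Helv.} \textbf{71} (1996), 144--167.

\bibitem{CIM}
E.~B.~Curtis, D.~Ingerman, and J.~A.~Morrow,
Circular planar graphs and resistor networks,
\emph{Linear Algebra Appl.} \textbf{283} (1998), 115--150.

\bibitem{cwikel}
M.~Cwikel,
Weak type estimates for singular values and the number of bound states of
Schr\"odinger operators,
\emph{Ann. of Math.} \textbf{106} (1977), 93--100.

\bibitem{fomin}
S.~Fomin,
Loop-erased walks and total positivity,
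\emph{Trans. Amer. Math. Soc.} \textbf{353} (2001), 3563--3583.

\bibitem{GM}
P.~G.~Grinevich and S.~V.~Manakov,
Inverse scattering problem for the two-dimensional Schr\"odinger operator, the
$\bar\partial$-method and nonlinear equations,
\emph{Funct. Anal. Appl.} \textbf{20} (1986), 94--103.

\bibitem{HM}
G.~Henkin and V.~Michel,
On the explicit reconstruction of a Riemann surface from its
Dirichlet--Neumann operator,
\emph{Geom. Funct. Anal.} \textbf{17} (2007), 116--155.

\bibitem{HPS}
N.~Hyv\"onen, P.~Piiroinen, and O.~Seiskari,
Point measurements for a Neumann-to-Dirichlet map and the Calder\'on problem in
the plane, arXiv:1204.0346.

\bibitem{ingerman}
D.~V.~Ingerman,
Discrete and continuous Dirichlet-to-Neumann maps in the layered case,
\emph{SIAM J. Math. Anal.} \textbf{31} (2000), 1214--1234.

\bibitem{IM}
D.~Ingerman and J.~A.~Morrow,
On a characterization of the kernel of the Dirichlet-to-Neumann map for a
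planar region,
\emph{SIAM J. Math. Anal.} \textbf{29} (1998), 106--115.

\bibitem{KS}
R.~Killip and B.~Simon,
Sum rules for Jacobi matrices and their applications to spectral theory,
\emph{Ann. of Math.} \textbf{158} (2003), 253--321.

\bibitem{lam}
T.~Lam,
Electroid varieties and a compactification of the space of electrical networks,
\emph{Adv. Math.} \textbf{338} (2018), 549--600.

\bibitem{nachman}
A.~I.~Nachman,
Global uniqueness for a two-dimensional inverse boundary value problem,
\emph{Ann. of Math.} \textbf{143} (1996), 71--96.

\bibitem{NRT}
A.~Nachman, I.~Regev, and D.~Tataru,
A nonlinear Plancherel theorem with applications to global well-posedness for
the defocusing Davey--Stewartson equation and to the inverse boundary value
problem of Calder\'on,
\emph{Invent. Math.} \textbf{220} (2020), 395--451.

\bibitem{postnikov}
A.~Postnikov,
Total positivity, Grassmannians, and networks, arXiv:math/0609764.

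\bibitem{SW}
G.~Segal and G.~Wilson,
Loop groups and equations of KdV type,
\emph{Publ. Math. IH\'ES} \textbf{61} (1985), 5--65.

\bibitem{sharafutdinov}
V.~A.~Sharafutdinov,
The geometrical problem of electrical impedance tomography in the disk,
\emph{Siberian Math. J.} \textbf{52} (2011), 178--190.

\bibitem{simon}
B.~Simon,
\emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., 2005.

\bibitem{sung}
L.-Y.~Sung,
An inverse scattering transform for the Davey--Stewartson~II equations, I--III,
\emph{J. Math. Anal. Appl.} \textbf{183} (1994), 121--154, 289--325, 477--494.

\end{thebibliography}

\end{document}
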